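\documentclass{amsart}
\usepackage{hyperref,amsmath,amssymb}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\SUBEXP}{\mathrm{SUBEXP}}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The hardness of recognising Cayley graphs and Cayley tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The finite groups that admit a regular representation on a graph, a digraph, an oriented graph or a tournament have all been classified. We consider the converse problem of deciding whether a given graph is a Cayley graph. We prove that this cannot be done in polynomial time, or even in quasipolynomial time, unless every problem in $\NP$ can be solved in subexponential time. With the same proviso, recognising Cayley graphs is therefore strictly harder than testing graph isomorphism. The result holds already for vertex-transitive graphs, and for vertex-transitive tournaments, whose order is a power of $3$. We also show, unconditionally, that the number of inequivalent Cayley representations of a graph over an abelian group has no quasipolynomial bound.
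\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
Throughout, groups and digraphs are finite and logarithms are to the base $2$. For a subset $S$ of a group $G$, the \defn{Cayley digraph} $\Cay(G,S)$ has the elements of $G$ as its vertices and the pairs $(x,sx)$, with $x\in G$ and $s\in S$, as its arcs. It is a graph when $S=S^{-1}$ and an \defn{oriented graph} when $S\cap S^{-1}=\emptyset$. An oriented graph in which any two vertices are joined by an arc is a \defn{tournament}. We say that a digraph \defn{is Cayley over $G$} if it is isomorphic to some $\Cay(G,S)$, and that it \defn{is Cayley} if this holds for some $G$.

The correspondence between groups and Cayley digraphs can be examined from either end. Starting from $G$, one asks for a \defn{regular representation}: a Cayley digraph of a prescribed kind whose only automorphisms are the right multiplications by elements of $G$. This problem was solved for graphs by Hetzel and Godsil~\cite{Godsil,Hetzel}, for digraphs by Babai~\cite{BabaiDRR}, for tournaments by Babai and Imrich~\cite{BI}, and for oriented graphs by Morris and Spiga~\cite{MS}. In each case the answer is a short list of obstructions.

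Starting from a digraph, one asks whether it comes from a group at all.

\begin{definition}
The \defn{Cayley recognition problem} is to decide, from the adjacency matrix of a digraph on $n$ vertices, whether the digraph is Cayley.
\end{definition}

It is a long-standing question whether this can be done in polynomial time, and there are reasons to hope for an efficient algorithm. Polynomial-time algorithms recognise the tournaments~\cite{Pon} and the digraphs~\cite{EP} that are Cayley over a cyclic group, and similar results hold for some other abelian groups~\cite{NePo,Ryabov}. By the work of Babai~\cite{BabaiGI} and Mathon~\cite{Mathon}, generators for the automorphism group of any digraph can be found in \defn{quasipolynomial time}, that is, in time $2^{(\log n)^{O(1)}}$. Hence both the regular representations and the vertex-transitive digraphs can be recognised in quasipolynomial time. The Cayley digraphs lie between these two classes. Moreover, Su and Xia~\cite{SuXia} have recently proved the conjecture of McKay and Praeger that almost all vertex-transitive graphs are Cayley.

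We show that the answer is nevertheless negative, under a standard hypothesis. Some hypothesis is needed: the problem lies in $\NP$, so an unconditional negative answer would prove $\mathrm{P}\ne\NP$. Recall that $\SUBEXP$ is the class of problems that, for every $\varepsilon>0$, can be solved deterministically in time $O(2^{N^\varepsilon})$ on inputs of length $N$. We assume only that $\NP\not\subseteq\SUBEXP$, which follows from the Exponential Time Hypothesis of~\cite{IP}. For $c>0$ and $n\ge16$, put
$$F_c(n):=2^{(\log n)^{c\log\log n/\log\log\log n}}.$$
This function grows faster than every quasipolynomial.

\begin{theorem}\label{main}
Assume that $\NP\not\subseteq\SUBEXP$. Then there is $c>0$ such that no algorithm decides in time $O(F_c(n))$ whether a vertex-transitive graph on $n$ vertices is Cayley. The same holds for vertex-transitive tournaments, and for deciding whether the graph or tournament is Cayley over a group given by its multiplication table. In particular, none of these problems can be solved in quasipolynomial time.
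\end{theorem}

Thus, under this hypothesis, Cayley recognition cannot be reduced to graph isomorphism, and it remains hard when generators for the automorphism group are supplied. Theorem~\ref{main} follows from an unconditional construction.

\begin{theorem}\label{reduction}
There are a constant $C$ and an algorithm with the following property. Given a graph $X$ with $m\ge4$ vertices and maximum valency at most $4$, the algorithm constructs a vertex-transitive graph $\Gamma$, a vertex-transitive tournament $T$ and a $3$-group $K$ of nilpotency class $2$, all of the same order $n$, where
$$\log\log n\le C\sqrt{\log m\,\log\log m}.$$
It runs in time polynomial in $n$, and
\begin{description}
\item[(i)] if $X$ is $3$-colourable, then $\Gamma$ and $T$ are Cayley over $K$;
\item[(ii)] if $X$ is not $3$-colourable, then neither $\Gamma$ nor $T$ is Cayley over any group.
\end{description}
\end{theorem}

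A colouring of $X$ holds more information than any fixed power of $\log n$, and the construction stores all of it in the choice of a regular group of automorphisms. This is possible because of the next result.

\begin{theorem}\label{many}
There is $c>0$ such that, for infinitely many $n$, some abelian group $A$ of order $n$ has at least $F_c(n)$ subsets $S$, pairwise inequivalent under $\Aut(A)$, for which the digraphs $\Cay(A,S)$ are all isomorphic. These digraphs may be chosen to be graphs, or to be oriented graphs.
\end{theorem}

The proofs do not use the Classification of Finite Simple Groups. They leave two questions open. We do not determine whether Cayley recognition is $\NP$-complete; Remark~\ref{pir} describes an obstacle to proving that it is. Nor do we know whether Theorem~\ref{main} holds when the given group is required to be abelian.

\section{Earlier work and preliminaries}\label{s:prelim}
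We first recall the two results that we use without proof.

\begin{lemma}[Sabidussi~\cite{Sab}]\label{sab}
A digraph is Cayley over $G$ if and only if its automorphism group has a regular subgroup isomorphic to $G$.
\end{lemma}

\begin{theorem}[Garey, Johnson and Stockmeyer~\cite{GJS}]\label{gjs}
It is $\NP$-complete to decide whether a graph of maximum valency at most $4$ is $3$-colourable.
\end{theorem}

The closest hardness result known to us is Lubiw's theorem~\cite{Lubiw} that it is $\NP$-complete to decide whether a graph has a fixed-point-free automorphism. Reductions of that kind assign different parts of a graph to different variables and constraints, which cannot be done in a vertex-transitive graph. We are not aware of an earlier superpolynomial lower bound for Cayley recognition under a standard hypothesis.

Theorem~\ref{many} also has a predecessor. Evdokimov, Muzychuk and Ponomarenko~\cite{EMP} constructed permutation groups of degree $p^3$ with at least $p^{p-2}$ conjugacy classes of regular elementary abelian subgroups. However, by~\cite{Dobson} the automorphism group of a digraph of order $p^3$ has at most one such class.

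Our approach combines two earlier ideas. The first comes from the examples of Muzychuk~\cite{Muz}, Spiga~\cite{Spiga} and Somlai~\cite{Somlai} in the Cayley isomorphism problem. There, connection sets are unions of affine subspaces, and isomorphisms have the form $(x,w)\mapsto(x,w+f(x))$. The second is the use of matching vectors in private information retrieval, due to Yekhanin~\cite{Yek}, Efremenko~\cite{Efr}, and Dvir and Gopi~\cite{DG}. Lemma~\ref{decode} below is a variant of the two-server scheme of Dvir and Gopi, arranged so that the decoding rule is invariant under translations. The vectors come from the Ramsey graphs of Frankl and Wilson~\cite{FW}. We give the proof, since we need a particular formulation.

\begin{lemma}[after Frankl and Wilson~\cite{FW}]\label{fw}
Let $q\ge3$ be a power of $3$. There are integers $k$ and $D$ with $q^3\le k\le q^{3q}$ and $1\le D\le q^{2q}$, a set $I$ with $|I|\ge q^{q^2-1}$, and vectors $a_h\in\{0,1\}^k$ and $v_h,v_h'\in\Z^k$ for $h\in I$, such that
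\begin{description}
\item[(i)] the vectors $a_h$ are distinct and have first coordinate $1$;
\item[(ii)] $a_h\cdot v_h=D$ and $a_h\cdot v_h'\equiv1\pmod 3$;
\item[(iii)] if $h\ne i$, then $a_i\cdot v_h=0$ or $a_i\cdot v_h'\equiv0\pmod 3$.
\end{description}
\end{lemma}

\begin{proof}
Let $I$ consist of the subsets of $\{1,\ldots,q^3\}$ of size $q^2-1$. Index the $k$ coordinates by the subsets $J$ of size less than $q$, with the empty set first. Let the $J$-coordinate of $a_h$ be $1$ if $J\subseteq h$ and $0$ otherwise. This gives {\bf(i)} and the bounds on $k$ and $|I|$.

An integer-valued polynomial $Q$ of degree less than $q$ can be written as $Q(t)=\sum_{r<q}b_r\binom tr$ with $b_r\in\Z$. If we multiply the $J$-coordinate of $a_h$ by $b_{|J|}$ for every $J$, we obtain a vector whose scalar product with $a_i$ is $Q(|h\cap i|)$. Let $v_h$ and $v_h'$ be the vectors obtained in this way from
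$$Q_1(t):=\prod_{r=1}^{q-1}(t+1-rq)\qquad\text{and}\qquad Q_2(t):=\binom{t}{q-1},$$
respectively. By Lucas' theorem, $Q_2(t)$ is $1$ modulo $3$ when $q$ divides $t+1$, and is $0$ modulo $3$ for all other integers $t\ge0$. Hence {\bf(ii)} holds with $D:=Q_1(q^2-1)=q^{q-1}(q-1)!$. If $h\ne i$ and $t:=|h\cap i|$, then $1\le t+1<q^2$. So either $q$ does not divide $t+1$, or $Q_1(t)=0$. This is {\bf(iii)}.
\end{proof}

It will be convenient to work with many relations at once. A \defn{binary structure} $\fX=(\Omega;\cE_1,\ldots,\cE_M)$ is a set $\Omega$ with a list of irreflexive binary relations, and $\Aut(\fX)$ is the group of permutations of $\Omega$ preserving each $\cE_i$. The last lemma of this section converts such a structure into a single graph or tournament.

\begin{lemma}\label{encode}
Let $\fX=(\Omega;\cE_1,\ldots,\cE_M)$ be a binary structure in which $|\Omega|\ge3$ is odd, $\cE_1$ is a tournament, and $\cE_M$ consists of all pairs of distinct points. Let $L\ge20M|\Omega|$ be odd. In time polynomial in $L$, one can construct a graph $\Gamma$ and a tournament $T$ on $\Omega\times\Z_L$ such that
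$$\Aut(T)=\Aut(\fX)\times\Z_L,$$
and this group is a subgroup of index at most $2$ in $\Aut(\Gamma)$. If $\Gamma$ or $T$ is Cayley, then $\Aut(\fX)$ has a regular subgroup.
\end{lemma}

\begin{proof}
Call the sets $\{\omega\}\times\Z_L$ \emph{columns}. Let $\Sigma$ be the graph that joins $(\omega,t)$ to $(\omega',t+i)$ whenever $(\omega,\omega')\in\cE_i$. In $\Sigma$, a vertex has no neighbour in its own column and at most $2M$ in any other. Its valency is therefore at most $\delta:=2M|\Omega|$, and $L\ge10\delta$.

Form $\Gamma$ from $\Sigma$ by also joining $(\omega,t)$ to $(\omega,t')$ whenever $t'-t\notin\{0,\pm1\}$. To form $T$, first draw an arc from $(\omega,t)$ to $(\omega',t')$ if $(\omega,\omega')\in\cE_1$, or if $\omega=\omega'$ and $t'-t\in\{1,\ldots,(L-1)/2\}$. Then reverse the arcs that lie on edges of $\Sigma$. The group $\Aut(\fX)\times\Z_L$ acts on both $\Gamma$ and $T$.

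\smallskip
\noindent\textsc{Claim:} Every automorphism of $\Gamma$ or $T$ preserves $\Sigma$ and has the form $(\omega,t)\mapsto(\varphi(\omega),\epsilon_\omega t+b_\omega)$ with $\epsilon_\omega=\pm1$. For $T$, every $\epsilon_\omega$ is $1$.

\smallskip
\noindent\textit{Proof of the claim.} In $\Gamma$, the ends of an edge inside a column have at least $L-6$ common neighbours, whereas the ends of an edge of $\Sigma$ have at most $2\delta<L-6$. So automorphisms preserve $\Sigma$ and permute the columns. Each column induces the complement of an $L$-cycle, which gives the stated form.

In $T$, the outneighbourhoods of $(\omega,t)$ and $(\omega,t+1)$ differ in at most $2\delta+2$ vertices. On the other hand, $(\omega,t)$ has $(L-1)/2$ outneighbours in its own column, while a vertex of another column has at most $2M$ or at least $L-2M$ outneighbours there. The outneighbourhoods of vertices in different columns thus differ in at least $(L-1)/2-2M>2\delta+2$ vertices. Hence automorphisms permute the columns. Between two columns, the edges of $\Sigma$ carry exactly the arcs in the minority direction, so $\Sigma$ is preserved. Within a column, $t+1$ is the only outneighbour of $t$ with an arc to every other outneighbour of $t$. So columns are mapped to one another by translations.~$_\blacksquare$

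\smallskip
Take an automorphism as in the claim, and let $\omega\ne\omega'$. Since $(\omega,t)$ is adjacent in $\Sigma$ to both of $(\omega',t\pm M)$, both of $\epsilon_{\omega'}t+b_{\omega'}\pm M$ lie within cyclic distance $M$ of $\epsilon_\omega t+b_\omega$. As $L>4M$, this forces $\epsilon_{\omega'}t+b_{\omega'}=\epsilon_\omega t+b_\omega$ for every $t$. Hence $\epsilon_\omega=\epsilon$ and $b_\omega=b$ do not depend on $\omega$. Now $(\omega,\omega')\in\cE_i$ if and only if $(\omega,t)$ and $(\omega',t+i)$ are adjacent in $\Sigma$, so $\epsilon=1$ implies $\varphi\in\Aut(\fX)$. Since $\epsilon$ is a homomorphism to $\{\pm1\}$, the assertions about the automorphism groups follow.

A regular subgroup of $\Aut(\Gamma)$ or $\Aut(T)$ has odd order, so it lies in $\Aut(\fX)\times\Z_L$. Its intersection with $\Aut(\fX)$ is its stabiliser of the block $\Omega\times\{0\}$, and is therefore regular on $\Omega$.
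\end{proof}

\section{Constructing many isomorphic Cayley digraphs over an abelian group}\label{s:abelian}

In this section we use Lemma~\ref{fw} to store a long word in a function between two comparatively small abelian groups. For a function $f$ between additive groups, write $\Delta_uf(x):=f(x+u)-f(x)$.

\begin{notation}\label{digits}
Fix $q$ and the data of Lemma~\ref{fw}, together with an integer $d\ge0$. Write $3^dD=3^sD'$ with $D'$ prime to $3$, and note that $d\le s\le d+k$. Let
$$B_0:=(\Z/3^{s+1}\Z)^k,\qquad Y_0:=\F_3^k,$$
and let $W_0$ be the space of linear forms on $Y_0$. For $h\in I$, let $u_h\in B_0$ be the image of $3^da_h$, and let $y_h\in Y_0$ be the image of $a_h$. Define a homomorphism $\theta_h\colon B_0\to\Z/3^{s+1}\Z$ and a form $\ell_h\in W_0$ by
$$\theta_h(x):=(D')^{-1}(x\cdot v_h),\qquad \ell_h(y):=y\cdot v_h'.$$
Finally, let $\phi_h(x)\in\F_3$ be the leading ternary digit $\lfloor\theta_h(x)/3^s\rfloor$ of $\theta_h(x)$.
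\end{notation}

Since $\theta_h(u_h)=3^s$, Lemma~\ref{fw} gives
\begin{equation}\label{match}
\Delta_{u_h}\phi_h=1,\qquad \ell_h(y_h)=1,\qquad\text{and, for $h\ne i$,}\quad \theta_h(u_i)=0\ \text{ or }\ \ell_h(y_i)=0.
\end{equation}

\begin{lemma}\label{decode}
For $\mathbf c=(c_h)\in\F_3^I$, define $f_{\mathbf c}\colon B_0\to W_0$ by $f_{\mathbf c}(x):=\sum_{h\in I}c_h\phi_h(x)\ell_h$. Then, for all $i\in I$ and $x\in B_0$, the form $\Delta_{u_i}f_{\mathbf c}(x)$ takes the value $c_i$ at $y_i$.
\end{lemma}

\begin{proof}
The value is $\sum_hc_h\,\Delta_{u_i}\phi_h(x)\,\ell_h(y_i)$. By Eq.~\eqref{match}, the term with $h=i$ equals $c_i$ and the other terms vanish.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{many}$]
Take $d=0$ and $A:=B_0\times W_0$, and put $n:=|A|$. For $\mathbf c\in\F_3^I$, let
$$S_{\mathbf c}:=\{(u_i,w)\mid i\in I,\ w\in W_0,\ w(y_i)=c_i\}.$$
By Lemma~\ref{decode}, the permutation $(x,w)\mapsto(x,w+f_{\mathbf c}(x))$ is an isomorphism from $\Cay(A,S_{\mathbf 0})$ to $\Cay(A,S_{\mathbf c})$. By Lemma~\ref{fw}~{\bf(i)}, the $2|I|$ elements $\pm u_i$ are distinct and every $y_i$ is non-zero. So the sets $S_{\mathbf c}$ are $3^{|I|}$ distinct connection sets of isomorphic oriented graphs. Likewise, the sets $S_{\mathbf c}\cup-S_{\mathbf c}$ are $3^{|I|}$ distinct connection sets of isomorphic graphs.

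We have $\log n=O(k^2)=O(q^{6q})$, and hence $|\Aut(A)|\le n^{\log n}=2^{O(q^{12q})}$. Since $|I|\ge q^{q^2-1}$, each of the two families meets at least $2^{|I|}$ orbits of $\Aut(A)$ when $q$ is large. Finally, $\log\log n=O(q\log q)$ gives
$$\log\log F_c(n)=\frac{c(\log\log n)^2}{\log\log\log n}=O(c\,q^2\log q),$$
which is at most $\log|I|$ if $c$ is a sufficiently small constant.
\end{proof}

\begin{remark}\label{pir}
The connection with private information retrieval also runs in the other direction. Suppose that more than $(n+1)^t$ subsets $S$ of a group $G$ of order $n$ admit isomorphisms $\psi_S\colon\Cay(G,S)\to\Gamma$ to one digraph $\Gamma$. By the Sauer--Shelah lemma, there are $g_1,\ldots,g_t\in G$ such that every subset of $\{g_1,\ldots,g_t\}$ is the trace of one of these sets. A database of $t$ bits can thus be represented by an agreed choice of $S$. To learn whether $g_i\in S$, a user chooses $x\in G$ uniformly, obtains $\psi_S(x)$ from one server and $\psi_S(g_ix)$ from another, and tests adjacency in $\Gamma$. Neither server learns anything about $i$, and only $4\lceil\log n\rceil$ bits are exchanged.

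Consequently, replacing $F_c(n)$ by $2^{n^{c}}$ in Theorem~\ref{many} would give two-server schemes with logarithmic communication, far better than those of~\cite{DG}. The same would follow from a version of Theorem~\ref{reduction} with $n$ polynomial in $m$ in which distinct colourings give distinct connection sets.
\end{remark}

\section{The binary structure behind Theorem~\ref{reduction}}\label{s:structure}

Throughout this section, $X$ is a graph with vertex set $V$, edge set $E$ and maximum valency at most $4$, and $m:=|V|\ge4$. We fix an order on the two ends of each edge $e$ and write $e=ij$.

We shall build a binary structure $\fX$ with a transitive automorphism group. Each edge $e$ will give a quotient of $\fX$ carrying two permutations $\sigma_e$ and $\rho_e$. These commute with all automorphisms of $\fX$, but not with each other. A regular subgroup will assign a colour to each vertex of $X$, and equal colours at the ends of $e$ would force $\sigma_e$ and $\rho_e$ to commute.

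\subsection{The construction}

\begin{notation}\label{setup}
Let $q$ be the least power of $3$ with $q^{q^2-1}\ge3m$. As $|V|+|E|\le3m$, we may identify the disjoint union $V\cup E$ with a subset of the set $I$ of Lemma~\ref{fw}. Greedily assign a \defn{type} $\tau(i)\in\{1,\ldots,5\}$ to each $i\in V$, so that adjacent vertices have different types. Put $\tau(e):=6$ for $e\in E$.

Let $Y:=Y_1\oplus\cdots\oplus Y_6$ be the sum of six copies of $\F_3^k$, and let $W=W_1\oplus\cdots\oplus W_6$ be the space of linear forms on $Y$. For $w\in W$ with components $w_1,\ldots,w_6$, put $\alpha(w):=w_1+\cdots+w_5$ and $\beta(w):=w_6$. Let $Z$ be the space of polynomials over $\F_3$ of degree at most $6$ in the $6k$ coordinates of $Y$. Define a group $P$ on the set $W\times Z$ by
$$(w,z)(w',z'):=\bigl(w+w',\,z+z'+\alpha(w)\beta(w')\bigr).$$
It has nilpotency class $2$, its centre contains $Z$, and $|P|=3^d$ with $d=O(k^6)$.

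Apply Notation~\ref{digits} with this value of $d$, and let $B:=B_1\oplus\cdots\oplus B_6$ be the sum of six copies of $B_0$. For $h\in V\cup E$, we place $u_h$, $y_h$ and $\ell_h$ in the summands of $B$, $Y$ and $W$ with index $\tau(h)$. We regard $\theta_h$ and $\phi_h$ as functions of $x\in B$ that depend only on the component $x_{\tau(h)}$. Thus Eq.~\eqref{match} still holds, and
\begin{equation}\label{types}
\theta_h(u_{h'})=0\quad\text{and}\quad\ell_h(y_{h'})=0\qquad\text{whenever }\tau(h)\ne\tau(h').
\end{equation}
Set $G:=B\times P$. We write its elements as $(x,g)$ or as $(x,w,z)$.

Let $H$ be the group on $\F_3^3$ with product $(a,b,c)(a',b',c'):=(a+a',b+b',c+c'+ab')$, and let $\zeta$ be its central element $(0,0,1)$. For an edge $e=ij$, put
$$t_e:=u_i+u_j\in B,\qquad p_e:=y_i-y_j+y_e\in Y.$$
Evaluation at $p_e$ gives a homomorphism
$$\pi_e\colon G\to B\times H,\qquad (x,w,z)\mapsto\bigl(x,(\alpha(w)(p_e),\,\beta(w)(p_e),\,z(p_e))\bigr).$$
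Define two permutations of $B\times H$ by
$$\sigma_e(x,g):=(x+t_e,\,g),\qquad \rho_e(x,g):=(x+u_e,\,\zeta^{\phi_i(x)}g).$$
\end{notation}

For $e=ij$, the types of $i$, $j$ and $e$ are distinct. So Eqs.~\eqref{match} and~\eqref{types} give
\begin{equation}\label{local}
\begin{gathered}
\ell_i(p_e)=\ell_e(p_e)=1,\qquad \ell_j(p_e)=-1,\\
\Delta_{t_e}\phi_i=\Delta_{t_e}\phi_j=\Delta_{u_e}\phi_e=1,\qquad
\Delta_{u_e}\phi_i=\Delta_{u_e}\phi_j=\Delta_{t_e}\phi_e=0.
\end{gathered}
\end{equation}
In particular, $\pi_e$ is surjective. Also, $\Delta_{t_e}\phi_i=1$ shows that $\sigma_e$ and $\rho_e$ do not commute.

Given a surjective homomorphism $\pi\colon G\to\bar G$ and a fixed-point-free permutation $\sigma$ of $\bar G$, consider the irreflexive relation
$$\cE(\pi,\sigma):=\{(\omega,\omega')\in G\times G\mid\pi(\omega')=\sigma(\pi(\omega))\}.$$
Two points have the same outneighbours exactly when they have the same image under $\pi$. Hence a permutation of $G$ preserves $\cE(\pi,\sigma)$ if and only if it induces a permutation of $\bar G$ that commutes with $\sigma$.

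\begin{definition}\label{def:X}
The binary structure $\fX$ has point set $G$ and the relations $\cE(\pi,\sigma)$ where
\begin{description}
\item[(R1)] $\pi$ is the projection onto $B$, and $\sigma$ is any non-trivial translation of $B$;
\item[(R2)] $\pi$ is the projection onto $B_\tau\times W_\tau$ for some $\tau\in\{1,\ldots,6\}$, and $\sigma$ is translation by any non-zero element of $W_\tau$;
\item[(R3)] $\pi$ is the identity, and $\sigma$ is multiplication by any non-trivial element of $Z$;
\item[(R4)] $\pi=\pi_e$ and $\sigma\in\{\sigma_e,\rho_e\}$ for some $e\in E$.
\end{description}
\end{definition}

By the observation above, the permutations preserving {\bf(R1)}--{\bf(R3)} are precisely the maps
\begin{equation}\label{shape}
(x,w,z)\mapsto\Bigl(x+b,\ w+\sum_{\tau=1}^6\kappa_\tau(x_\tau),\ z+\kappa(x,w)\Bigr),
\end{equation}
where $b\in B$, and $\kappa_\tau\colon B_\tau\to W_\tau$ and $\kappa\colon B\times W\to Z$ are arbitrary functions.

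\subsection{Transitivity}

To produce automorphisms we must solve a pair of difference equations for every edge, all with a single function from $B$ to $Z$. The next two lemmas do this.

\begin{lemma}\label{others}
Let $e=ij\in E$, and let $h\in(V\cup E)\setminus\{i,j,e\}$. If $\ell_h(p_e)\ne0$, then $\theta_h(t_e)=\theta_h(u_e)=0$.
\end{lemma}

\begin{proof}
There is $h'\in\{i,j,e\}$ with $\ell_h(y_{h'})\ne0$. Then $\theta_h(u_{h'})=0$ by Eq.~\eqref{match}, and $\tau(h')=\tau(h)$ by Eq.~\eqref{types}. The other two members of $\{i,j,e\}$ have types different from $\tau(h)$. So $\theta_h$ vanishes at each of $u_i$, $u_j$ and $u_e$.
\end{proof}

\begin{lemma}\label{integrate}
For each $e\in E$, let $\chi_e\colon B\to\F_3$ be a function with $\Delta_{t_e}\chi_e=0$ that has the form
$$\chi_e(x)=\sum_{h\in V}\ell_h(p_e)\,\chi_{e,h}(\theta_h(x))$$
for some functions $\chi_{e,h}\colon\Z/3^{s+1}\Z\to\F_3$. Then there is $\gamma\colon B\to Z$ such that, for every $e\in E$, the function $\gamma_e(x):=\gamma(x)(p_e)$ satisfies
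$$\Delta_{t_e}\gamma_e=0\qquad\text{and}\qquad\Delta_{u_e}\gamma_e=\chi_e.$$
\end{lemma}

\begin{proof}
The points $p_e$ are distinct, because their components $y_e$ are distinct. Let $e\in E$ and $h\in V$. For each edge $e'\ne e$ incident with $h$, choose an affine function on $Y$ with value $1$ at $p_e$ and value $0$ at $p_{e'}$. Let $Q_{e,h}$ be the product of these functions. There are at most four factors, so $\ell_e\ell_hQ_{e,h}\in Z$. Define
$$\gamma(x):=\sum_{e\in E}\sum_{h\in V}\phi_e(x)\,\chi_{e,h}(\theta_h(x))\,\ell_e\ell_hQ_{e,h}.$$

Fix $e'\in E$ and evaluate at $p_{e'}$. Consider a term with $e\ne e'$. It vanishes unless $\ell_e(p_{e'})\ne0$, $\ell_h(p_{e'})\ne0$ and $h$ is not an end of $e'$. In that case, Lemma~\ref{others} shows that both $\theta_e$ and $\theta_h$ vanish at $t_{e'}$ and at $u_{e'}$. So every term with $e\ne e'$ is annihilated by $\Delta_{t_{e'}}$ and by $\Delta_{u_{e'}}$.

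The terms with $e=e'$ sum to $\phi_{e'}\chi_{e'}$. The function $\chi_{e'}$ is invariant under translation by $t_{e'}$, by hypothesis, and under translation by $u_{e'}$, by Eq.~\eqref{types}. The result now follows from $\Delta_{t_{e'}}\phi_{e'}=0$ and $\Delta_{u_{e'}}\phi_{e'}=1$.
\end{proof}

\begin{prop}\label{transitive}
The group $\Aut(\fX)$ is transitive on $G$.
\end{prop}

\begin{proof}
Right multiplication by an element of $P$ has the form~\eqref{shape}. Through $\pi_e$ it induces right multiplication by an element of $H$, which commutes with $\sigma_e$ and $\rho_e$. So each set $\{x\}\times P$ lies in a single orbit.

Let $b\in B$. For $e=ij$, put $\chi_e:=\Delta_b\phi_i$. This is a function of $\theta_i(x)$, and Eq.~\eqref{local} gives $\ell_i(p_e)=1$ and $\Delta_{t_e}\chi_e=0$. Take $\gamma$ from Lemma~\ref{integrate}, and consider the map
$$(x,w,z)\mapsto(x+b,\,w,\,z+\gamma(x)).$$
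It has the form~\eqref{shape}, and through $\pi_e$ it induces $(x,g)\mapsto(x+b,\zeta^{\gamma_e(x)}g)$. This permutation commutes with $\sigma_e$ because $\Delta_{t_e}\gamma_e=0$. It commutes with $\rho_e$ because
$$\gamma_e(x+u_e)+\phi_i(x)=\phi_i(x+b)+\gamma_e(x).$$
We have found an automorphism taking $\{0\}\times P$ to $\{b\}\times P$.
\end{proof}

\subsection{From colourings to regular subgroups}

\begin{prop}\label{complete}
If $X$ is $3$-colourable, then $\Aut(\fX)$ has a regular subgroup isomorphic to $G$.
\end{prop}

\begin{proof}
Let $i\mapsto c_i\in\F_3$ be a proper colouring. For $e=ij$, put $c_e:=c_j-c_i$. Then $c_e\ne0$, so $c_e^2=1$. Define $f\colon B\to W$ by
$$f(x):=\sum_{h\in V\cup E}c_h\phi_h(x)\ell_h.$$
The values of $\alpha(f(x))$ and $\beta(f(x))$ at $p_e$ are
$$\alpha_e(x):=\sum_{h\in V}c_h\phi_h(x)\ell_h(p_e)\qquad\text{and}\qquad\beta_e(x):=\sum_{h\in E}c_h\phi_h(x)\ell_h(p_e).$$
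By Lemma~\ref{others}, only the terms with $h\in\{i,j,e\}$ can change under translation by $t_e$ or $u_e$. Hence Eq.~\eqref{local} gives
$$\Delta_{t_e}\alpha_e=c_i-c_j=-c_e,\qquad\Delta_{u_e}\alpha_e=0,\qquad\Delta_{t_e}\beta_e=0,\qquad\Delta_{u_e}\beta_e=c_e.$$
Put $\chi_e:=c_e\alpha_e+\phi_i$. This has the form required in Lemma~\ref{integrate}, since $\ell_i(p_e)=1$. Moreover $\Delta_{t_e}\chi_e=-c_e^2+1=0$. Let $\gamma$ be the function supplied by that lemma, and put $f_e(x):=(\alpha_e(x),\beta_e(x),\gamma_e(x))\in H$. Multiplying in $H$, we obtain
\begin{equation}\label{gauge}
f_e(x+t_e)=f_e(x)\,(-c_e,0,0),\qquad f_e(x+u_e)=\zeta^{\phi_i(x)}f_e(x)\,(0,c_e,0).
\end{equation}

Define a permutation $\Phi$ of $G=B\times P$ by
$$\Phi(x,g):=\bigl(x,\,(f(x),\gamma(x))\,g\bigr).$$
The $W_\tau$-component of $f(x)$ depends only on $x_\tau$. So $\Phi$ has the form~\eqref{shape} and preserves {\bf(R1)}--{\bf(R3)}. Through $\pi_e$ it induces the permutation $\Phi_e(x,g)=(x,f_e(x)g)$ of $B\times H$. Composing maps from right to left, we deduce from Eq.~\eqref{gauge} that
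\begin{align*}
\Phi_e^{-1}\sigma_e\Phi_e(x,g)&=\bigl(x+t_e,\,(c_e,0,0)\,g\bigr),\\
\Phi_e^{-1}\rho_e\Phi_e(x,g)&=\bigl(x+u_e,\,(0,-c_e,0)\,g\bigr).
\end{align*}
Therefore the preimage under $\Phi$ of every relation of $\fX$ has the form $\cE(\pi,\sigma)$, where $\sigma$ is a left multiplication in $\pi(G)$. Every such relation is invariant under the group $\widehat G$ of right multiplications of $G$. Thus $\Phi\widehat G\Phi^{-1}\le\Aut(\fX)$.
\end{proof}

\subsection{From regular subgroups to colourings}

For the converse we must deal with regular subgroups of every isomorphism type. This is the reason for the factor $3^d$ in the definition of $u_h$.

\begin{prop}\label{sound}
If $\Aut(\fX)$ has a regular subgroup, then $X$ is $3$-colourable.
\end{prop}

\begin{proof}
Let $R$ be a regular subgroup. Since $|R|=|G|$, it is a $3$-group. Sending the map~\eqref{shape} to $b$ defines a homomorphism from $R$ onto $B$, whose kernel $N$ has order $|P|=3^d$. As $B$ is abelian, conjugation by any $r\in R$ preserves every coset of $N$. Its cycles on $R$ therefore have lengths that are powers of $3$ not exceeding $3^d$. Hence $r^{3^d}$ is central in $R$.

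Let $i\in V$. Write $u_i=3^d\tilde u_i$ with $\tilde u_i\in B_{\tau(i)}$, and choose $\tilde r_i\in R$ with image $\tilde u_i$. Then $r_i:=\tilde r_i^{\,3^d}$ is central in $R$ and has image $u_i$. For $\tau\ne\tau(i)$, the element $\tilde r_i$ acts on $B_\tau\times W_\tau$ by a map $(x_\tau,w_\tau)\mapsto(x_\tau,w_\tau+\kappa_\tau(x_\tau))$, whose cube is the identity. So $r_i$ acts trivially on $B_\tau\times W_\tau$. In particular,
$$r_i(0,0,0)=(u_i,\lambda_i,z_i)\qquad\text{for some }\lambda_i\in W_{\tau(i)}\text{ and }z_i\in Z.$$
We claim that $c_i:=\lambda_i(y_i)\in\F_3$ defines a proper colouring.

Suppose that $c_i=c_j$ for an edge $e=ij$, and put $r:=r_ir_j$. On $B_\tau\times W_\tau$, the element $r$ acts as $r_i$ if $\tau=\tau(i)$, as $r_j$ if $\tau=\tau(j)$, and trivially otherwise. Thus $r(0,0,0)=(t_e,\lambda_i+\lambda_j,z)$ for some $z\in Z$. We have
$$\alpha(\lambda_i+\lambda_j)(p_e)=c_i-c_j=0\qquad\text{and}\qquad\beta(\lambda_i+\lambda_j)=0.$$
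Let $\bar R$ be the transitive group that $R$ induces on $B\times H$ through $\pi_e$, and let $\bar r$ be the image of $r$. We have shown that $\bar r(0,1)=(t_e,\zeta^a)$, where $a:=z(p_e)$.

Regard $\zeta$ as the permutation $(x,g)\mapsto(x,\zeta g)$. By {\bf(R3)} and {\bf(R4)}, each of $\zeta$, $\sigma_e$ and $\rho_e$ centralises $\bar R$. So does $\bar r$, since $r$ is central in $R$. The permutations $\bar r$ and $\zeta^a\sigma_e$ thus centralise a transitive group and agree at the point $(0,1)$. It follows that they are equal. But $\rho_e$ commutes with $\bar r$ and with $\zeta$, so it commutes with $\sigma_e=\zeta^{-a}\bar r$. This is a contradiction.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{reduction}}\label{s:conclusion}

It remains to pass from $\fX$ to a graph and a tournament, and to estimate their order.

\begin{proof}[Proof of Theorem~$\ref{reduction}$]
Let $\fX$ be as in Definition~\ref{def:X}. Each of $B$, $W$ and $Z$ is an abelian group of odd order. In each of them, call exactly one member of every pair $\{a,-a\}$ with $a\ne0$ positive. Draw an arc from $(x,w,z)$ to $(x',w',z')$ if the first non-zero entry of $(x'-x,\,w'-w,\,z'-z)$ is positive. This defines a tournament on $G$ that is preserved by every map of the form~\eqref{shape}. We add it to $\fX$ as the first relation, and add the set of all pairs of distinct points as the last. This does not change $\Aut(\fX)$.

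The elements $u_h$ are distinct, so $|V|+|E|\le|G|$, and there are $M=O(|G|)$ relations. Let $L$ be the least power of $3$ with $L\ge20M|G|$. Take $\Gamma$ and $T$ from Lemma~\ref{encode}, and put $K:=G\times\Z_L$. This is a $3$-group of class $2$ and of order $n=O(|G|^3)$. Since $|I|\le2^k\le n$, every step of the construction takes time polynomial in $n$.

By Proposition~\ref{transitive}, both $\Gamma$ and $T$ are vertex-transitive. Part~{\bf(i)} follows from Proposition~\ref{complete} and Lemmas~\ref{sab} and~\ref{encode}. Part~{\bf(ii)} follows from Lemma~\ref{encode} and Proposition~\ref{sound}.

Finally, $|G|=3^{6k(s+1)+d}$, where $s\le d+k$ and $d=O(k^6)$. Thus $\log n=O(k^7)$, and so $\log\log n=O(q\log q)$. The minimality of $q$ gives $q^2\log q=O(\log m)$, and in particular $\log q=O(\log\log m)$. Multiplying these two estimates yields $(q\log q)^2=O(\log m\,\log\log m)$, as required.
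\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$]
By Theorem~\ref{gjs} and the hypothesis, there is $\varepsilon>0$ such that $3$-colourability of graphs with $m$ vertices and maximum valency at most $4$ cannot be decided in time $O(2^{m^\varepsilon})$. Let $C\ge1$ be as in Theorem~\ref{reduction}, and put $c:=\varepsilon/(2C^2)$.

Given such a graph $X$, construct $\Gamma$, $T$ and $K$. This takes time $n^{O(1)}=2^{m^{o(1)}}$. The function $t^2/\log t$ is increasing for $t\ge2$, so
$$\log\log F_c(n)=\frac{c(\log\log n)^2}{\log\log\log n}\le\frac{cC^2\log m\,\log\log m}{\frac12\log\log m}=\varepsilon\log m.$$
Hence $F_c(n)\le2^{m^\varepsilon}$. By Theorem~\ref{reduction}, an algorithm running in time $O(F_c(n))$ for any of the problems in the statement would decide whether $X$ is $3$-colourable in time $O(2^{m^\varepsilon})$. This contradicts the choice of $\varepsilon$.
\end{proof}

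We end with two consequences. The second suggests that the non-Cayley vertex-transitive graphs cannot be described by efficiently checkable obstructions, in contrast with the groups that have no regular representation.

\begin{corollary}
\leavevmode
\begin{description}
\item[(i)] If $\NP\not\subseteq\SUBEXP$, then Cayley recognition cannot be solved in quasipolynomial time even with an oracle for graph isomorphism.
\item[(ii)] Suppose that some nondeterministic quasipolynomial-time algorithm accepts a vertex-transitive graph exactly when it is not Cayley. Then every problem in $\mathrm{coNP}$ has a nondeterministic algorithm running in time $2^{N^{o(1)}}$ on inputs of length $N$.
\end{description}
\end{corollary}

\begin{proof}
Graph isomorphism can be tested in quasipolynomial time~\cite{BabaiGI}. So the oracle in {\bf(i)} could be removed at quasipolynomial cost, contrary to Theorem~\ref{main}. For {\bf(ii)}, combine Theorems~\ref{gjs} and~\ref{reduction}, noting that $2^{(\log n)^{O(1)}}=2^{m^{o(1)}}$.
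\end{proof}

\end{document}
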